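\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ball}{\mathbb B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\title{How unlikely is it for Internal DLA to take a given shape?}
\author{Claude}
\date{Autonomous unpublished manuscript}

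\begin{document}

\begin{abstract}
In Internal DLA, random walkers leave a source one at a time and settle at the first empty site they find. We compute the law of the resulting cluster: on any graph, the probability of a given set of $n$ sites is $n!$ times the volume of an explicit polytope. We use this to prove a large deviation principle at speed $n$ on $\Z^d$, for every $d\ge2$, both for the final shape and for the whole growth process. The cost of a Lipschitz domain $D$ of unit volume is the maximum of $\int_D\log h$ over positive superharmonic functions with $h(0)=1$. On the cylinder $\Z_N\times\Z$ we obtain an exact formula for the stationary distribution, and determine the logarithm of the stationary probability of a regular profile up to an error of nearly surface order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Internal Diffusion-Limited Aggregation (IDLA) is the following growth process on $\Z^d$. Put $A(0)=\emptyset$. Given $A(n-1)$, run a fresh simple random walk from the origin until it first stands outside $A(n-1)$, and add that site to form $A(n)$. The typical behaviour of this process is well understood. The cluster is asymptotically a ball \cite{LBG}, and its distance from the ball is at most logarithmic \cite{AG1,AG2,JLS1,JLS2}. Its averaged fluctuations are Gaussian \cite{JLS3}, and the same holds on cylinders \cite{JLS4,BSY}. For more general sources, the limit shape solves an obstacle problem \cite{LP}.

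Much less is known about the law of the cluster itself. Levine and Silvestri \cite{LS} showed that on a cylinder IDLA has a stationary distribution modulo vertical shifts, and that this distribution is concentrated on profiles of logarithmic height. They used this to bound the time needed to forget a typical profile (see also \cite{S}). These results single out the likely clusters, but do not say how much weight any one cluster carries. Here we ask:

\begin{center}
\emph{With what probability does IDLA produce a prescribed cluster?}
\end{center}

We start with an exact answer, which requires no geometry. Let the walkers follow any Markov chain on a countable set, with initial law $\theta$. Write $G_A(y,x)$ for the expected number of visits to $x$ made by a walker started at $y$ before it leaves $A$. For a measure $\nu$, put $\nu G_A(x)=\sum_y\nu(y)G_A(y,x)$. If $A_0\subseteq A$ and $m=\#(A\setminus A_0)$, let $p(A_0,A)$ be the probability that IDLA started from $A_0$ equals $A$ after $m$ steps.

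\begin{Theorem}[The exact law]\label{th:exact}
Assume that $B=A\setminus A_0$ has $m<\infty$ elements, and that the chain almost surely leaves $A$ from every starting point. Then
\[ p(A_0,A)=m!\,\Vol\big(Q(A_0,A)\big), \]
where $\Vol$ is $m$-dimensional volume and
\[ Q(A_0,A):=\big\{\nu\in[0,\infty)^B:\ \nu G_A(x)\le\theta G_A(x)\text{ for all }x\in A\big\}. \]
\end{Theorem}

For example, on $\Z$ with $\theta=\delta_0$, $A_0=\emptyset$ and $A=\{0,1\}$, the polytope is the triangle with vertices $(0,0)$, $(1,0)$, $(0,\frac12)$, and $p=\frac12$.

\begin{Remark}
On $\Z$, the law of IDLA is known to be given by Eulerian numbers \cite{DF,M}. For several sources it is given by Postnikov's mixed Eulerian numbers, which are mixed volumes \cite{Po,Pe,NT}. This is the closest precedent for Theorem~\ref{th:exact}. The exponential variables that appear below can be read as capacities of sites. The link between diffusion-limited growth and flow through a medium with exponential capacities goes back to Chan, Hughes and Paterson \cite{CHP}.
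\end{Remark}

From now on the walkers are simple random walks. A function on $A$ is extended by zero outside $A$, and is \emph{superharmonic on $A$} if at each site of $A$ it is at least the average of its neighbouring values. In $\Z^d$, a \emph{cluster} is a finite connected set containing the origin.

\begin{Definition}[Cost of a cluster]
The cost of a cluster $A\subset\Z^d$ is
\[ \cJ(A):=\sup\Big\{\sum_{y\in A}\log h(y):\ h>0\text{ superharmonic on }A,\ h(0)=1\Big\}. \]
\end{Definition}

The next result says that the cost determines the probability of a cluster, up to a boundary term.

\begin{Theorem}[The probability of a cluster]\label{th:single}
For $d\ge2$ there is a constant $C=C(d)$ such that every cluster $A\subset\Z^d$ with $n$ sites satisfies
\[ \exp\Big(-\cJ(A)-C\log(2n)\sum_{y\in A}\frac1{\dist(y,A^c)}\Big)\le\PP\big(A(n)=A\big)\le e^{-\cJ(A)} . \]
\end{Theorem}

If $A$ consists of the lattice points in a smooth domain dilated by $r$, then $n$ is of order $r^d$, while the error in the exponent is $O(r^{d-1}\log^2r)$.

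We now turn to macroscopic shapes. Let $\cX$ be the space of measurable subsets of $\R^d$ of finite volume, modulo null sets, with distance $|D\triangle D'|$. For $A\subset\Z^d$ write
\[ [A]_n:=n^{-1/d}\big(A+[-\tfrac12,\tfrac12)^d\big). \]
Let $\cP$ be the space of increasing paths $(D_t)_{0\le t\le1}$ in $\cX$ with $|D_t|=t$, equipped with the uniform distance. Define $X_n\in\cP$ by $X_n(k/n)=[A(k)]_n$. Between these times, the newest cube is filled at constant speed in the first coordinate direction.

\begin{Definition}[Cost of a shape]\label{def:rate}
For $D\in\cX$, let $\cU(D)$ be the set of $u\in L^1(\R^d)$ such that $u\ge0$, $u=0$ a.e.\ outside $D$, and $\nu_u:=\delta_0+\Delta u$ is a positive measure. Let $\nu_u'$ denote the density of its absolutely continuous part. For $D'\subseteq D$ with $m=|D\setminus D'|>0$, set
\[ I(D\mid D'):=\inf_{u\in\cU(D)}\int_{D\setminus D'}\log\frac1{m\,\nu_u'(x)}\,dx . \]
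If $m=0$, set $I(D\mid D'):=0$. Put $I(D):=I(D\mid\emptyset)$ if $|D|=1$, and $I(D):=\infty$ otherwise. For a path in $\cP$, put
\[ S\big((D_t)\big):=\sup_{0=t_0<\dots<t_k=1}\ \sum_{i=1}^kI(D_{t_i}\mid D_{t_{i-1}}). \]
\end{Definition}

Testing against dilates of a cutoff function shows that $\nu_u$ is a probability measure. One should think of it as the law of a Brownian motion stopped no later than its exit from $D$ (cf.\ \cite{R}). The integral above is $m$ times the relative entropy of the uniform law on $D\setminus D'$ with respect to $\nu_u$, and so is nonnegative.

Our main result is the following.

\begin{Theorem}[Large deviations]\label{th:LDP}
Let $d\ge2$. The function $I$ has compact sublevel sets, and for every Borel set $F\subseteq\cX$
\[ -\inf_{F^\circ}I\le\liminf_{n\to\infty}\frac{\log\PP([A(n)]_n\in F)}n\le\limsup_{n\to\infty}\frac{\log\PP([A(n)]_n\in F)}n\le-\inf_{\overline F}I . \]
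Moreover, the paths $X_n$ satisfy the large deviation principle in $\cP$ at speed $n$, with good rate function $S$.
\end{Theorem}

To our knowledge, no large deviation principle for the shape of IDLA was previously known in any dimension $d\ge2$. The deviation estimates in \cite{AG1,AG2,JLS1,JLS2} are designed for holes and thin tentacles, which carry no macroscopic volume.

For regular shapes and paths, the rate functions take a simple form. Let $\Ball_*$ be the ball of unit volume centred at the origin.

\begin{Theorem}[The rate function]\label{th:rate}
Let $d\ge2$.
\begin{itemize}
\item[(i)] If $D$ is a bounded Lipschitz domain containing $0$, and $D'\subseteq D$ is measurable, then
\[ I(D\mid D')=\max\Big\{\int_{D\setminus D'}\log h:\ h>0\text{ superharmonic on }D,\ h(0)=1\Big\}<\infty . \]
\item[(ii)] Let $(D_t)\in\cP$. Assume that for $t\in(0,1]$ the $D_t$ are bounded smooth domains containing $0$, whose boundaries move smoothly with outward normal velocity $V_t>0$. If $\omega_t$ is the density of harmonic measure on $\partial D_t$ seen from $0$, then
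\[ S\big((D_t)\big)=\int_0^1\int_{\partial D_t}V_t\log\frac{V_t}{\omega_t}\,d\sigma\,dt . \]
\item[(iii)] $I(D)=0$ if and only if $D=\Ball_*$.
\end{itemize}
\end{Theorem}

Thus the action of a smooth path is the accumulated relative entropy of its velocity with respect to harmonic measure. By the contraction principle, $I(D)$ is the least action of a path ending at $D$. Part (i) solves this control problem over moving boundaries by a concave maximization on the final domain alone.

\begin{Remark}
It follows that for each $\e\in(0,2)$ the probability of $|[A(n)]_n\triangle\Ball_*|\ge\e$ lies between $e^{-Cn}$ and $e^{-cn}$ for large $n$. Here $c,C\in(0,\infty)$ depend on $\e$ and $d$. For the lower bound, take $D$ to be a long thin box.
\end{Remark}

Finally, we return to the cylinder $\Z_N\times\Z$, with $N\ge3$. Call the second coordinate the \emph{level}, and let $R_k$ be the set of sites of level at most $k$. Start IDLA from $R_0$, with walkers released uniformly on level $0$, and translate the cluster down whenever level $1$ is full. This is the \emph{Shifted IDLA} chain of \cite{LS}. It is positive recurrent \cite[Section~6.1]{LS}, and we write $\mu_N$ for its stationary distribution.

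The states of this chain, which we call \emph{profiles}, are the connected sets $A\supseteq R_0$ such that $A\not\supseteq R_1$ and $n_A:=\#(A\setminus R_0)<\infty$. For a profile $A$, let $\gamma(x)$ be the limit of $G_A(y,x)$ as the level of $y$ tends to $-\infty$, and set $K_x(y):=G_A(y,x)/\gamma(x)$. Define
\[ \cJ_\infty(A):=\sup_h\sum_{y\in A}\log h(y), \]
where $h$ ranges over positive superharmonic functions on $A$ that are harmonic below some level and tend to $1$ at $-\infty$.

\begin{Theorem}[The stationary distribution]\label{th:stat}
Let $A$ be a profile, and let $E_*$ and $(E_y)_{y\in A}$ be independent exponential variables of mean one. Then
\begin{equation}\label{eq:mu}
\mu_N(A)=\frac1N\,\PP\Big(\sum_{y\in A}E_y\big(K_x(y)-1\big)\le E_*\ \text{ for all }x\in A\Big).
\end{equation}
Moreover, there is an absolute constant $C$ such that, for $N$ large enough and with $L=\log(N+n_A)$, every profile satisfies
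\begin{equation}\label{eq:mubounds}
0\le-\log\mu_N(A)-\cJ_\infty(A)\le CNL^2+CL\sum_{y\in A\setminus R_0}\frac1{\min\{N,\dist(y,A^c)\}} .
\end{equation}
\end{Theorem}

For the region below a Lipschitz graph dilated by $N$, the right side of \eqref{eq:mubounds} is $O(N\log^2N)$, while the volume scale is $N^2$. So $\cJ_\infty$ plays for this nonreversible two-dimensional chain the role of the nonlocal free energy found by Derrida, Lebowitz and Speer \cite{DLS} for the open exclusion process in one dimension. On the cylinder we do not pass to a continuum limit, and we make no claim about the forgetting time studied in \cite{LS}.

\subsection{Outline of the proofs}

\subsubsection{Theorem \ref{th:exact}: one pyramid for each site}
Harmonic measure is a vertex of $Q(A_0,A)$. Coning from this vertex cuts the polytope into pyramids, one for each possible position of the next particle. Their heights are the transition probabilities of IDLA.

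\subsubsection{Theorem \ref{th:single}: the best simplex}
Each positive superharmonic function defines a simplex containing the polytope, and $\cJ(A)$ selects the smallest one. This is in the spirit of the maximum entropy method of Barvinok and Hartigan \cite{BH}. The centre of the smallest simplex satisfies all the constraints. We show that a random point does too, once we shrink its coordinate at $y$ by a proportion of order $\log n/\dist(y,A^c)$.

\subsubsection{Theorem \ref{th:LDP}: few clusters have bounded cost}
The difficulty is that there are exponentially many clusters, most of them very rough. We show that rescaled clusters of cost $O(n)$ form a relatively compact family in $\cX$. There are therefore only $e^{o(n)}$ of them, and a union bound loses nothing. For the lower bound, we approximate an arbitrary shape of finite cost by level sets of smooth potentials.

\subsubsection{Theorem \ref{th:stat}: starting from far below}
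We apply the finite results to IDLA started from $R_{-M}$. Letting $M\to\infty$ gives \eqref{eq:mu}. For \eqref{eq:mubounds}, we show that the cost has essentially converged once $M$ is of order $NL$.

\subsection{Organization of the paper}
Section~\ref{sec:exact} proves Theorem~\ref{th:exact}, and Section~\ref{sec:prelim} contains three lemmas. Theorems~\ref{th:single} and~\ref{th:stat} are proved in Sections~\ref{sec:single} and~\ref{sec:stat}. The two halves of Theorem~\ref{th:LDP} occupy Sections~\ref{sec:upper} and~\ref{sec:lower}, and Section~\ref{sec:rate} proves Theorem~\ref{th:rate}. Two technical steps are postponed to the appendices.

\section{The exact law}\label{sec:exact}

We first note that in the definition of $Q=Q(A_0,A)$ the constraints at $x\in B$ imply all the others. Indeed, let $x\in A_0$, and let $P$ be the transition matrix. Put $k(z,x)=\sum_{w\in A_0}P(z,w)G_{A_0}(w,x)$. Decomposing according to the last visit to $B$ gives, for $\nu$ supported on $B$,
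\[ \nu G_A(x)=\sum_{z\in B}\nu G_A(z)\,k(z,x),\qquad\theta G_A(x)\ge\sum_{z\in B}\theta G_A(z)\,k(z,x). \]
Note also that $Q$ is bounded, since $\nu(x)\le\nu G_A(x)$.

\begin{proof}[Proof of Theorem \ref{th:exact}]
We use induction on $m$. For $m=0$ both sides equal $1$. Let $m\ge1$, and for $y\in B$ let $\omega(y)$ be the probability that the first particle settles at $y$. Then
\begin{equation}\label{eq:first}
p(A_0,A)=\sum_{y\in B}\omega(y)\,p(A_0\cup\{y\},A).
\end{equation}
By the strong Markov property, $\theta G_A=\omega G_A$ on $B$. Hence
\[ Q=\{\nu\in[0,\infty)^B:\ \nu G_A\le\omega G_A\text{ on }B\}. \]
If $\omega=0$, then $Q=\{0\}$ and both sides of the theorem vanish.

Otherwise, take $\nu\in Q$ and let $s=\min\{\nu(y)/\omega(y):\omega(y)>0\}$. Since $\nu\ge s\omega$, the constraints force $s\le1$, with $s=1$ only if $\nu=\omega$. If $s<1$, then $(\nu-s\omega)/(1-s)$ belongs to $Q$ and vanishes at a site $y$ achieving the minimum. Thus $Q$ is the union, over $y$ with $\omega(y)>0$, of the pyramids with apex $\omega$ and base
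\[ Q\cap\{\nu(y)=0\}=Q(A_0\cup\{y\},A). \]
The pyramids indexed by $y\neq y'$ meet only in the hyperplane $\nu(y)/\omega(y)=\nu(y')/\omega(y')$. The pyramid indexed by $y$ has height $\omega(y)$. Therefore
\[ \Vol(Q)=\frac1m\sum_{y\in B}\omega(y)\Vol\big(Q(A_0\cup\{y\},A)\big), \]
and comparison with \eqref{eq:first} completes the induction.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

Below, the graph is either $\Z^d$ with $d\ge2$ and $\theta=\delta_0$, or the cylinder with $\theta$ uniform on a level. We write $\cL f(x)$ for the average of $f$ over the neighbours of $x$, minus $f(x)$. The kernel $G_A$ is symmetric, and we set $G_Af=fG_A$ and $\theta h=\sum_y\theta(y)h(y)$. Open Euclidean balls are denoted by $\Ball(x,s)$. The constants $c,C$ may change from line to line.

We call $(A_0,A)$ \emph{admissible} if $A$ is connected and contains the support of $\theta$, the walk leaves $A$ almost surely, and $B=A\setminus A_0$ has $1\le m<\infty$ sites.

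\subsection{Duality}
For an admissible pair, define
\[ \cJ(A\mid A_0):=\sup\Big\{\sum_{y\in B}\log h(y):\ h>0\text{ bounded, superharmonic on }A,\ \theta h=1\Big\}. \]
Taking $h=1$ shows that this is nonnegative. On $\Z^d$ we have $\cJ(A\mid\emptyset)=\cJ(A)$. Restricting $h$ to smaller sets shows that nested clusters $A_1\subset\dots\subset A_k$ satisfy, with $A_0=\emptyset$,
\begin{equation}\label{eq:subadd}
\cJ(A_k)\le\sum_{i=1}^k\cJ(A_i\mid A_{i-1}).
\end{equation}

\begin{Lemma}\label{le:dual}
Let $(A_0,A)$ be admissible and $Q=Q(A_0,A)$. Every $h$ allowed in the supremum satisfies $\sum_B\nu h\le1$ for all $\nu\in Q$. The supremum is attained by a function $h=G_A\lambda$, with $\lambda\ge0$ supported on $B$, such that $(1/(mh(y)))_{y\in B}\in Q$. Moreover,
\begin{equation}\label{eq:primal}
\cJ(A\mid A_0)=\min_{\nu\in Q}\sum_{y\in B}\log\frac1{m\,\nu(y)} .
\end{equation}
\end{Lemma}

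\begin{proof}
Since $h$ is bounded and the walk leaves $A$, we have $h=G_A\lambda$ with $\lambda=-\cL h\ge0$ on $A$. So for $\nu\in Q$,
\[ \sum_B\nu h=\sum_A\lambda\cdot\nu G_A\le\sum_A\lambda\cdot\theta G_A=\theta h=1 . \]
The inequality of arithmetic and geometric means now gives ``$\le$'' in \eqref{eq:primal}.

As $A$ is connected, $Q$ contains points with all coordinates positive. Let $\nu$ maximize $\sum_B\log\nu(y)$ over $Q$. There are Lagrange multipliers $\lambda\ge0$, supported on the tight constraints in $B$, such that $1/(m\nu)=G_A\lambda$ on $B$. The function $h=G_A\lambda$ is bounded, positive and superharmonic on $A$. Since the constraints charged by $\lambda$ are tight, $\theta h=\sum_B\nu h=1$. This $h$ gives equality in \eqref{eq:primal}.
\end{proof}

\subsection{Ratios of superharmonic functions}
Such a ratio cannot be concentrated at one site.

\begin{Lemma}\label{le:ratio}
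Let $d\ge2$, $s\ge2$ and $U=\Ball(z,s)\cap\Z^d$ with $z\in\Z^d$. If $f,h$ are positive and superharmonic on $U$, then
\[ \sum_{y\in U}\frac{f(y)}{h(y)}\ge\frac{c\,s^2}{\log s}\cdot\frac{f(z)}{h(z)} . \]
\end{Lemma}

\begin{proof}
Stopping the walk when it hits $z$ or leaves $U$ gives $f(y)\ge f(z)G_U(z,y)/G_U(z,z)$. Also $G_U(z,z)\le C\log s$. Let $(Y_t)$ be the walk from $z$, and let $\tau$ be its exit time from $U$. For $t\le s^2/2$, Doob's inequality gives $\PP(\tau>t)\ge\frac12$. By Cauchy--Schwarz and superharmonicity,
\[ \EE\Big[\frac1{h(Y_t)};\,t<\tau\Big]\ge\frac{\PP(t<\tau)^2}{\EE[h(Y_t);\,t<\tau]}\ge\frac1{4h(z)} . \]
Summing over these $t$ yields $\sum_yG_U(z,y)/h(y)\ge s^2/(8h(z))$, and the lemma follows.
\end{proof}

\subsection{The zero set of a potential}
A function $u\in\cU(D)$ is subharmonic on $\R^d\setminus\{0\}$, and we use its upper semicontinuous version there. Since $u\in L^1$, the sub-mean value inequality shows that $u\to0$ at infinity. The next lemma is a special case of a theorem in \cite{APR}, and has a short direct proof.

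\begin{Lemma}\label{le:zero}
If $u\in\cU(D)$ for some measurable $D\subseteq\R^d$, then $\nu_u'=0$ a.e.\ on $\{u=0\}$.
\end{Lemma}

\begin{proof}
Almost every $x\in\{u=0\}$ is a density point of this set, is different from $0$, and satisfies $\nu_u(\Ball(x,s))/|\Ball(x,s)|\to\nu_u'(x)$ as $s\to0$. For such $x$, Green's formula shows that the mean of $u$ over $\Ball(x,s)$ is
\[ \Big(\frac{\nu_u'(x)}{2(d+2)}+o(1)\Big)s^2 . \]
By subharmonicity, the supremum of $u$ over $\Ball(x,s)$ is at most $2^d$ times its mean over $\Ball(x,2s)$, and so is $O(s^2)$. But $u$ vanishes on all but a fraction $o(1)$ of $\Ball(x,s)$. Hence the mean is $o(s^2)$, and $\nu_u'(x)=0$.
\end{proof}

\section{The probability of a single cluster}\label{sec:single}

Theorem~\ref{th:single} is the case $A_0=\emptyset$ of the following statement.

\begin{Proposition}\label{pr:two}
Let $(A_0,A)$ be admissible. For $y\in B$ let $\delta(y)=\dist(y,B^c)$, replaced on the cylinder by $\min\{N/4,\dist(y,B^c)\}$. Then, with $C$ depending only on the dimension,
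\[ \exp\Big(-C\log(2m)\sum_{y\in B}\frac1{\delta(y)}\Big)\le p(A_0,A)\,e^{\cJ(A\mid A_0)}\le1 . \]
\end{Proposition}

\begin{proof}
Let $h$ be the maximizer in Lemma~\ref{le:dual}, and write $\cJ=\cJ(A\mid A_0)$. The polytope $Q$ lies in the simplex $\{\nu\ge0:\sum_B\nu h\le1\}$, whose volume is $e^{-\cJ}/m!$. By Theorem~\ref{th:exact}, $p(A_0,A)e^{\cJ}$ is therefore the probability that a uniform point of this simplex lies in $Q$. This proves the upper bound.

For the lower bound, let $E_*$ and $(E_y)_{y\in B}$ be independent exponentials of mean one, and let $Z$ be their sum. A uniform point of the simplex is $\nu(y)=E_y/(Zh(y))$. Set $w_x(y)=G_A(y,x)/h(y)$. Lemma~\ref{le:dual} gives $\sum_Bw_x\le m\,\theta G_A(x)$. So $\nu\in Q$ as soon as $Z\ge m$ and the event
\[ \mathcal A:=\Big\{\sum_{y\in B}w_x(y)(E_y-1)\le0\text{ for all }x\in B\Big\} \]
occurs. Integrating over $E_*$, we get
\begin{equation}\label{eq:reduce}
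p(A_0,A)e^{\cJ}\ge\EE\big[e^{-Y};\,\mathcal A\big],\qquad Y:=\Big(m-\sum_{y\in B}E_y\Big)_+ .
\end{equation}

We now change measure. For a large constant $K$, put
\[ \e_y:=\min\Big\{\frac12,\frac{K\log(2m)}{\delta(y)}\Big\}, \]
and call $y$ \emph{interior} if $\e_y<\frac12$. Under $\PP'$, let the $E_y$ be independent, exponential of mean $1-\e_y$ at interior sites, and uniform on $[0,\frac12]$ at the other sites. On the support of $\PP'$, the density of $\PP$ is at least $e^{-3\sum\e_y}$ times that of $\PP'$. Moreover $\EE'Y\le\frac32\sum\e_y+\sqrt m$, so
\begin{equation}\label{eq:Y}
\PP'\Big(Y\le6\sum_B\e_y+4\sqrt m\Big)\ge\frac34 .
\end{equation}

We claim that $\PP'(\mathcal A)\ge\frac34$. This is clear if there are no interior sites. Otherwise fix $x\in B$ and write $w=w_x$. Let $z$ minimize $\e_y/w(y)$ over interior sites, and put $t=\e_z/(2w(z))$. At an interior site, $a=tw(y)$ is at most $\e_y/2$, and hence
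\[ \log\EE'e^{a(E_y-1)}=-a-\log\big(1-a(1-\e_y)\big)\le-a\e_y+a^2\le-\frac{a\e_y}2 . \]
The same final bound holds at the other sites, where $E_y\le\frac12$. Thus the inequality indexed by $x$ fails with $\PP'$-probability at most $\exp(-\frac t2\sum_Bw(y)\e_y)$.

The lattice ball of radius $\delta(z)$ around $z$ is contained in $B$, and on the cylinder it is a copy of a ball in $\Z^2$. On this ball $\delta(y)\le2\delta(z)$, so $\e_y\ge\e_z/2$. Also $\delta(y)\le C\sqrt m$ for all $y\in B$, by counting sites. Lemma~\ref{le:ratio} with $f=G_A(\cdot,x)$ gives
\[ \frac t2\sum_Bw(y)\e_y\ge\frac{c\,\e_z^2\,\delta(z)^2}{\log\delta(z)}\ge cK^2\log(2m). \]
For $K$ large, a union bound over $x\in B$ proves the claim.

Combining the claim with \eqref{eq:reduce} and \eqref{eq:Y}, we find
\[ p(A_0,A)e^{\cJ}\ge\tfrac12\exp\Big(-9\sum_B\e_y-4\sqrt m\Big). \]
Since $\delta\le C\sqrt m$, we have $1\le\sqrt m\le C\sum_B1/\delta(y)$, and the lower bound follows.
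\end{proof}

\section{Stationary profiles}\label{sec:stat}

In this section we prove Theorem~\ref{th:stat}. Fix a profile $A$. For $M\ge1$, take $\theta$ uniform on level $-M$, and write
\[ B_M=A\setminus R_{-M},\qquad p_M=p(R_{-M},A),\qquad\cJ_M=\cJ(A\mid R_{-M}). \]
Then $p_M$ is the probability that Shifted IDLA goes from $R_0$ to $A$ in $n_A+MN$ steps. The chain has period $N$, since $n_A$ increases by one modulo $N$ at each step, and $R_0$ can return to itself in $N$ steps. Hence
\begin{equation}\label{eq:limit}
p_M\to N\mu_N(A)\quad\text{as }M\to\infty,\qquad\mu_N(A)\ge\mu_N(R_0)\,p_M\quad\text{for all }M.
\end{equation}

Let $\Pi$ be the $N\times N$ matrix giving the hitting distribution of a level from the level just below it. It is doubly stochastic. For $|k|\le N/2$, define $q_k\ge0$ by $\cosh q_k=2-\cos(2\pi k/N)$. The function $(a,j)\mapsto e^{2\pi ika/N+q_kj}$ is harmonic, so $\Pi$ has eigenvalues $e^{-q_k}$, with the Fourier modes as eigenvectors. Since $q_k\ge c|k|/N$, there is an integer $1\le\ell_0\le CN$ such that
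\begin{equation}\label{eq:doeblin}
\text{all entries of }\Pi^{\ell_0}\text{ are at least }\frac1{2N}.
\end{equation}
In particular, a bounded function that is harmonic below some level has constant level averages there, and converges exponentially fast at $-\infty$. So the series in \eqref{eq:mu} and in the definition of $\cJ_\infty$ converge. Moreover, $\theta G_A=\gamma$ on $B_M$.

\subsection{The exact formula}
By Lemma~\ref{le:dual} with $h=1$, the polytope $Q(R_{-M},A)$ lies in the standard simplex. Representing a uniform point of that simplex by exponentials, Theorem~\ref{th:exact} becomes
\[ p_M=\PP\big(F_M(x)\ge0\text{ for all }x\in B_M\big), \]
where
\[ F_M(x):=E_*\gamma(x)+\sum_{y\in B_M}E_y\big(\gamma(x)-G_A(y,x)\big). \]
Define $F_\infty$ in the same way, with $B_\infty=A$.

\begin{Lemma}\label{le:deep}
Almost surely there is a level below which $F_M(x)>0$ for all $M\le\infty$ and all $x\in B_M$.
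\end{Lemma}

The proof is in Appendix~\ref{app:deep}. For each of the finitely many remaining $x$, we have $F_M(x)\to F_\infty(x)$ almost surely. Also $F_\infty(x)\ne0$ almost surely, because $E_*$ has a density. Thus $p_M\to\PP(F_\infty\ge0\text{ on }A)$, and \eqref{eq:limit} gives \eqref{eq:mu}.

\subsection{Convergence of the cost}
The next lemma compares the cost of a finite transition with the stationary cost.

\begin{Lemma}\label{le:cut}
There is an absolute constant $C_1$ such that $\cJ_M\le\cJ_\infty(A)+1$ for $M=\lceil C_1NL\rceil$.
\end{Lemma}

\begin{proof}
For a positive function $\varphi$ on $\Z_N$ with mean one, let $e(\varphi)=-\sum\log\varphi\ge0$. Concavity of the logarithm gives $e(\Pi\varphi)\le e(\varphi)$. By \eqref{eq:doeblin}, $\Pi^{\ell_0}$ is the average of the uniform kernel and another doubly stochastic matrix, so $e(\Pi^{\ell_0}\varphi)\le e(\varphi)/2$. Therefore
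\begin{equation}\label{eq:esum}
\sum_{k\ge0}e(\Pi^k\varphi)\le2\ell_0\,e(\varphi).
\end{equation}

Let $h$ be the maximizer for $\cJ_M$ from Lemma~\ref{le:dual}, and let $a_j$ be its average on level $j$. As $h$ is bounded and harmonic on $R_{-M}$, we have $a_j=1$ for $j\le-M$. The sequence $(a_j)_{j\le0}$ is concave, so $a_j\le1$. For $-M<j\le0$, put
\[ s_j:=-\sum_{\text{level }j}\log h\ge0,\qquad T_j:=\sum_{-M<i\le j}s_i . \]
Let $h_j$ equal $h/a_j$ on and above level $j$, and let it be the bounded harmonic extension of these values below level $j$. This extension is at most $h/a_j$, so $h_j$ is superharmonic on $A$. It is therefore allowed in the definition of $\cJ_\infty$. The sum of $\log h$ over the sites of $A$ above level $j$ equals $\cJ_M+T_j$. Using $a_j\le1$ and \eqref{eq:esum}, we obtain
\begin{equation}\label{eq:cut}
\cJ_\infty(A)\ge\cJ_M+T_j-2\ell_0s_j .
\end{equation}

If $T_j\ge2\ell_0s_j$ for some $j$, we are done. Otherwise $T_{j-1}\le(1-\frac1{2\ell_0})T_j$ for all $j$, and so
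\[ s_{1-M}=T_{1-M}\le\Big(1-\frac1{2\ell_0}\Big)^{M-1}T_0 . \]
Now $h\le N$ on level $0$, and $h$ grows by a factor at most $4$ along each edge of $A$. Since $\cJ_M\ge0$, this gives
\[ T_0\le\sum_{A\setminus R_0}\log h\le n_A\log(N4^{n_A}). \]
For $C_1$ large it follows that $2\ell_0s_{1-M}\le1$, and \eqref{eq:cut} with $j=1-M$ concludes the proof.
\end{proof}

\subsection{The two-sided estimate}
A function $h$ allowed in $\cJ_\infty(A)$ is bounded, and has $\theta h=1$ for $M$ large. Proposition~\ref{pr:two} then gives $p_M\le\prod_{B_M}h^{-1}$. Letting $M\to\infty$ and optimizing over $h$ proves the first inequality in \eqref{eq:mubounds}.

For the second we use \cite[Theorem~1.2]{LS}. It implies that for large $N$, with $\mu_N$-probability at least $\frac12$, the profile is contained in $R_H$ with $H=\lceil C\log N\rceil$. A given empty site on the lowest incomplete level receives the next particle with probability at least $1/N$. So from such a profile, the shifted chain reaches $R_0$ within $NH$ steps with probability at least $N^{-NH}$. By stationarity,
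\[ \mu_N(R_0)\ge\frac{N^{-NH}}{2(NH+1)}\ge e^{-CN\log^2N}. \]
Take $M$ as in Lemma~\ref{le:cut}. For $y\in B_M$ we have
\[ \frac1{\delta(y)}\le\frac4N+\frac1{\dist(y,R_{-M})}+\frac1{\dist(y,A^c)} . \]
Summing level by level, and using $A^c\cap R_0=\emptyset$, gives
\[ \sum_{y\in B_M}\frac1{\delta(y)}\le CNL+C\sum_{y\in A\setminus R_0}\frac1{\min\{N,\dist(y,A^c)\}} . \]
Since $\log(2\#B_M)\le CL$, the second inequality in \eqref{eq:mubounds} follows from \eqref{eq:limit}, Proposition~\ref{pr:two} and Lemma~\ref{le:cut}. \qed

\section{The upper bound}\label{sec:upper}

We now work on $\Z^d$, and write $r=n^{1/d}$. Fix times $0=t_0<t_1<\dots<t_k\le1$. For $(D_1,\dots,D_k)\in\cX^k$ and $D_0=\emptyset$, put
\[ I_{\mathbf t}(D_1,\dots,D_k):=\sum_{i=1}^kI(D_i\mid D_{i-1}) \]
if the sets increase and $|D_i|=t_i$ for all $i$, and $I_{\mathbf t}:=\infty$ otherwise. In this section and the next we prove the large deviation principle, with rate $I_{\mathbf t}$, for
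\[ \mathbf X_n:=\big([A(\lfloor nt_i\rfloor)]_n\big)_{i\le k}. \]

\subsection{Clusters of bounded cost}

\begin{Proposition}\label{pr:liminf}
Let $n\to\infty$ along a sequence, and let $A_n$ be clusters with $\#A_n\le2n$.
\begin{itemize}
\item[(i)] If $\cJ(A_n)=O(n)$, then $[A_n]_n$ has a subsequence that converges in $\cX$.
\item[(ii)] If $A_n'\subsetneq A_n$, $[A_n']_n\to D'$ and $[A_n]_n\to D$, then
\[ \liminf_n\frac{\cJ(A_n\mid A_n')}n\ge I(D\mid D'). \]
\end{itemize}
\end{Proposition}

\begin{proof}
In case (i) set $A_n'=\emptyset$. Let $B_n=A_n\setminus A_n'$ and $m_n=\#B_n$. Passing to a subsequence, we may assume that $m_n/n\to m$, and that $\cJ(A_n\mid A_n')/n$ converges to its lower limit, which we may take to be finite. Both claims are trivial if $m=0$, so let $m>0$.

Let $\nu_n$ be the minimizer in \eqref{eq:primal}. The function $f_n=G_{A_n}(\delta_0-\nu_n)$ is nonnegative and vanishes outside $A_n$. Hence $\bar\nu_n:=\delta_0+\cL f_n$ is a probability measure on $\Z^d$ that equals $\nu_n$ on $A_n$. In particular $\|\cL f_n\|_1\le2$.

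We first bound $f_n$. The kernel $g_t$ of $e^{t\cL}$ is a product of one-dimensional unimodal kernels, and satisfies
\[ g_t\le Ct^{-d/2},\qquad\|g_t(\cdot+z)-g_t\|_1\le C|z|t^{-1/2}. \]
Also $\|f_n-g_t*f_n\|_1\le2t$. Summing over $A_n$ gives $\|f_n\|_1\le2t+Cnt^{-d/2}\|f_n\|_1$. Taking $t$ to be a large multiple of $r^2$, we get $\|f_n\|_1\le Cr^2$. Next, with $t=r^{4/3}|z|^{2/3}$,
\[ \|f_n(\cdot+z)-f_n\|_1\le4t+C|z|t^{-1/2}r^2\le Cr^2(|z|/r)^{2/3}. \]
Finally, since $\cL|y|^2=1$, we have $\sum_y|y|^2\bar\nu_n(y)=\|f_n\|_1\le Cr^2$.

On the rescaled cube of $y$, define $u_n=r^{d-2}f_n(y)/(2d)$ and $\rho_n=n\bar\nu_n(y)$. The bounds above show that the $u_n$ are bounded in $L^1$, and relatively compact in $L^1_{\rm loc}$ by the Kolmogorov--Riesz theorem. They also show that the probability densities $\rho_n$ are tight. Along a further subsequence,
\[ u_n\to u\text{ in }L^1_{\rm loc},\qquad\rho_n\to\nu\text{ weakly},\qquad\one_{[B_n]_n}\to\chi\text{ weak-$*$ in }L^\infty . \]
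Then $u\ge0$ and $u\in L^1$. Summation by parts against a smooth test function gives $\Delta u=\nu-\delta_0$.

Let $\sigma_n$ be the uniform law on $[B_n]_n$, and let $H$ denote relative entropy. By \eqref{eq:primal},
\[ \frac{\cJ(A_n\mid A_n')}n=\frac{m_n}n\,H(\sigma_n\mid\rho_n). \]
These entropies are bounded and the $\rho_n$ are tight, so the $\sigma_n$ are tight by the entropy inequality. Thus $\int\chi=m$, and $\sigma_n$ converges weakly to the law with density $\chi/m$. Relative entropy is jointly lower semicontinuous, so
\begin{equation}\label{eq:lsc}
\int\chi\log\frac\chi{m\,\nu_u'}\le\lim_n\frac{\cJ(A_n\mid A_n')}n<\infty .
\end{equation}

In case (ii), $\chi=\one_{D\setminus D'}$ and $u$ vanishes a.e.\ outside $D$, so \eqref{eq:lsc} is the claim.

In case (i), the identity $u_n(1-\one_{[A_n]_n})=0$ passes to the limit, giving $\chi=1$ a.e.\ on $\{u>0\}$. On $\{u=0\}$ we have $\nu_u'=0$ a.e.\ by Lemma~\ref{le:zero}, so \eqref{eq:lsc} forces $\chi=0$ a.e.\ there. Thus $\chi=\one_D$ with $D=\{u>0\}$. Both $|[A_n]_n|$ and $|[A_n]_n\cap D|$ tend to $|D|$, which means that $[A_n]_n\to D$ in $\cX$.
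\end{proof}

\subsection{Counting clusters}
Let $\cC_n(M)$ be the set of clusters $A$ with $\#A\le2n$ and $\cJ(A)\le Mn$.

\begin{Lemma}\label{le:count}
For each fixed $M$, we have $\#\cC_n(M)\le e^{o(n)}$.
\end{Lemma}

\begin{proof}
Fix $\beta\in(0,1)$ and a cluster $A^*$ with at most $2n$ sites. A cluster $A$ with $\#(A\triangle A^*)\le\beta n$ can be identified by testing sites for membership of $A\triangle A^*$, one at a time and according to a fixed rule. We first test the sites of $A^*$. We then test the neighbours of $A^*$ and of the sites of $A$ found so far. Since $A$ is connected and contains $0$, this determines $A$. There are at most $(6d+2)n$ tests, with at most $\beta n$ positive answers. So the number of such $A$ is at most
\[ \sum_{j\le\beta n}\binom{(6d+2)n}j\le e^{\kappa(\beta)n},\qquad\text{where }\kappa(\beta)\to0\text{ as }\beta\to0 . \]
Each $\cC_n(M)$ is finite. By Proposition~\ref{pr:liminf}(i), the set $\{[A]_n:n\ge1,\ A\in\cC_n(M)\}$ is therefore relatively compact. It is covered by finitely many balls of radius $\beta/2$, and so $\#\cC_n(M)\le C(M,\beta)e^{\kappa(\beta)n}$. Let $\beta\to0$.
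\end{proof}

\subsection{The union bound}
Let $F\subseteq\cX^k$ be closed. By the Markov property and Proposition~\ref{pr:two}, a nested sequence of clusters with $\#A_i=\lfloor nt_i\rfloor$ occurs with probability at most $e^{-J}$, where $J=\sum_i\cJ(A_i\mid A_{i-1})$.

There are at most $C^{kn}$ such sequences. If $J\le Mn$, then every $A_i$ lies in $\cC_n(M)$ by \eqref{eq:subadd}. Hence
\[ \PP(\mathbf X_n\in F)\le C^{kn}e^{-Mn}+\big(\#\cC_n(M)\big)^ke^{-J_n}, \]
where $J_n$ is the least value of $J$ among sequences with $J\le Mn$ whose rescaling lies in $F$, and $J_n=\infty$ if there are none. Proposition~\ref{pr:liminf} gives $\liminf J_n/n\ge\inf_FI_{\mathbf t}$. Using Lemma~\ref{le:count} and letting $M\to\infty$, we conclude that
\begin{equation}\label{eq:upper}
\limsup_n\frac1n\log\PP(\mathbf X_n\in F)\le-\inf_FI_{\mathbf t}.
\end{equation}

\section{The lower bound}\label{sec:lower}

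\subsection{Smooth approximation}
A set of finite cost need not be bounded or open. To use Proposition~\ref{pr:two}, we must approximate it by clusters with a regular boundary.

\begin{Proposition}\label{pr:limsup}
Let $I_{\mathbf t}(D_1,\dots,D_k)<\infty$ and $\eta>0$. For all large $n$ there are clusters $A_1\subsetneq\dots\subsetneq A_k$ such that, with $A_0=\emptyset$ and $B_i=A_i\setminus A_{i-1}$, for every $i$
\begin{gather*}
|[A_i]_n\triangle D_i|\le\eta,\qquad\cJ(A_i\mid A_{i-1})\le n\big(I(D_i\mid D_{i-1})+\eta\big),\\
\sum_{y\in B_i}\frac1{\dist(y,B_i^c)}=O(r^{d-1}\log r).
\end{gather*}
\end{Proposition}

\begin{proof}
Choose $u_i\in\cU(D_i)$ within $\eta/2$ of the infimum defining $I(D_i\mid D_{i-1})$, and write $\nu_i=\nu_{u_i}$. Then $\log\nu_i'$ is integrable on $D_i\setminus D_{i-1}$. By Lemma~\ref{le:zero}, $u_i>0$ a.e.\ on this set.

\emph{Step 1: level sets.} We treat one index $i$, and drop it from the notation. Given $\e>0$, choose $R>3$ such that $u\le\e/4$ outside $\Ball(0,R-2)$. Then choose $a\in(0,1)$ with $aR^2\le\e/4$. Let $\Gamma$ be the radial fundamental solution, with $-\Delta\Gamma=\delta_0$. Put $v=u-\Gamma$, so that $\Delta v=\nu$. Let $\varphi_j(x)=j^d\varphi(jx)$, where $\varphi$ is a smooth radial probability density supported in the unit ball, and set
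\[ W_j:=\Gamma+v*\varphi_j+a|x|^2 . \]
This function is smooth off the origin and tends to $+\infty$ at the origin. It equals $u*\varphi_j+a|x|^2$ for $|x|>1/j$. In particular, $W_j\le\e/2$ for $R-1\le|x|\le R$, and $W_j\to W:=u+a|x|^2$ a.e.

By Sard's theorem we can pick $b\in[\e,2\e]$ that is a regular value of every $W_j$ and satisfies $|\{W=b\}|=0$. The sets
\[ V^j:=\{|x|<R:W_j(x)>b\} \]
have smooth compact boundary. Their indicators converge a.e.\ to that of $U:=\{|x|<R:W(x)>b\}$. Up to null sets,
\begin{equation}\label{eq:U}
\{u>2\e\}\subseteq U\subseteq\{u>0\}\subseteq D .
\end{equation}

\emph{Step 2: discretization.} Fix $j$. By the expansions of the lattice Green function and potential kernel \cite[Theorems~4.3.1 and~4.4.4]{LL}, there is a function $\Gamma_r$ on $\Z^d$ such that
\[ \cL\Gamma_r=-\delta_0,\qquad\frac{r^{d-2}}{2d}\,\Gamma_r(y)=\Gamma(y/r)+O(r^{d-2}|y|^{-d})\quad(y\ne0). \]
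Define
\[ \Phi(y):=\Gamma_r(y)+2d\,r^{2-d}\big(v*\varphi_j+a|\cdot|^2-b\big)(y/r),\qquad\Lambda:=\{|y|<Rr:\Phi(y)>0\}. \]
For large $n$ and $|y|<Rr$, Taylor's formula gives
\begin{equation}\label{eq:LPhi}
\cL\Phi(y)\ge-\delta_0(y)+\frac{\nu*\varphi_j(y/r)+a}n .
\end{equation}
For small fixed $\varrho>0$ and large $n$, the minimum principle for $\Gamma_r$ shows that $\Phi>0$ on $\{|y|\le\varrho r\}$. For $|y|\ge\varrho r$ we have
\[ \Phi(y)=2d\,r^{2-d}\big(W_j(y/r)-b+O(r^{-2})\big). \]
As $b$ is a regular value, $\Lambda$ therefore agrees with $rV^j\cap\Z^d$ outside an $O(1)$-neighbourhood of $r\,\partial V^j$. In particular $\Lambda$ stays away from $|y|=Rr$. By \eqref{eq:LPhi} and the maximum principle, every component of $\Lambda$ contains $0$. So $\Lambda$ is a cluster.

\emph{Step 3: the cost.} Carry out Steps 1 and 2 for each $i$, with parameters $\e_i,R_i,a_i,b_i$ and a common $j$. Put $A_i=\Lambda_1\cup\dots\cup\Lambda_i$, so that $B_i\subseteq\Lambda_i$. The boundary of each $B_i$ lies within distance $O(1)$ of finitely many smooth compact hypersurfaces dilated by $r$. This gives the last assertion of the proposition.

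Define $\tilde\nu(y)=(\nu_i*\varphi_j(y/r)+a_i)/n$ on $B_i$, and $\tilde\nu=0$ elsewhere. By \eqref{eq:LPhi}, the nonnegative function $f=\Phi_i\one_{\Lambda_i}$ satisfies $\cL f\ge\tilde\nu-\delta_0$ on all of $\Z^d$. It vanishes outside $A_i$, so $G_{A_i}(\delta_0-\tilde\nu)\ge f\ge0$. In other words, $\tilde\nu\in Q(A_{i-1},A_i)$. With $T_i^j=V_i^j\setminus\bigcup_{l<i}V_l^j$, formula \eqref{eq:primal} yields
\[ \limsup_n\frac{\cJ(A_i\mid A_{i-1})}n\le-|T_i^j|\log|T_i^j|+\int_{T_i^j}\log\frac1{\nu_i*\varphi_j+a_i}. \]
As $j\to\infty$ we have $\nu_i*\varphi_j\to\nu_i'$ a.e., and the integrand is at most $\log(1/a_i)$. Let $T_i=U_i\setminus\bigcup_{l<i}U_l$. By Fatou's lemma, the upper limit of the right side is at most
\begin{equation}\label{eq:cost}
-|T_i|\log|T_i|+\int_{U_i\setminus D_{i-1}}\log\frac1{\nu_i'}+|T_i\cap D_{i-1}|\log\frac1{a_i}.
\end{equation}

Put $e_l=|(D_l\setminus D_{l-1})\setminus U_l|$. By \eqref{eq:U}, $e_l\to0$ as $\e_l\to0$. Moreover,
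\[ \Big|D_i\,\triangle\bigcup_{l\le i}U_l\Big|\le\sum_{l\le i}e_l,\qquad|T_i\cap D_{i-1}|\le\sum_{l<i}e_l . \]
As all the $\e_l$ tend to $0$, the first two terms of \eqref{eq:cost} therefore converge to
\[ \int_{D_i\setminus D_{i-1}}\log\frac1{(t_i-t_{i-1})\,\nu_i'}\le I(D_i\mid D_{i-1})+\frac\eta2 . \]
The third term can be made arbitrarily small by choosing the parameters in the order $i=k,k-1,\dots,1$, so that $a_i$ is fixed before $\e_l$ for $l<i$. Taking $j$ large and then $n$ large finishes the proof.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th:LDP}}
Take the clusters of Proposition~\ref{pr:limsup}. By Proposition~\ref{pr:two}, the event that $A(\#A_i)=A_i$ for all $i$ has probability at least
\[ \exp\big(-n\,(I_{\mathbf t}(D_1,\dots,D_k)+k\eta)-O(r^{d-1}\log^2r)\big). \]
On this event, $A(\lfloor nt_i\rfloor)$ and $A_i$ differ in at most $\eta n+1$ sites. So each coordinate of $\mathbf X_n$ is within $2\eta+1/n$ of $D_i$. As $\eta$ is arbitrary, this proves the lower bound matching \eqref{eq:upper} on open sets.

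Next we check that $\{I_{\mathbf t}\le M\}$ is compact. Given a sequence in this set, Proposition~\ref{pr:limsup} approximates its $l$th term within $1/l$ by rescaled clusters of total cost at most $(M+1/l)n_l$, where $n_l\to\infty$. By \eqref{eq:subadd} and Proposition~\ref{pr:liminf}, a subsequence converges, and its limit satisfies $I_{\mathbf t}\le M$. The case $k=1$, $t_1=1$ is the first assertion of the theorem.

Since $X_n(t)$ is within $1/n$ of $[A(\lfloor nt\rfloor)]_n$, the finite-dimensional marginals of $X_n$ satisfy the same large deviation principles. The Dawson--G\"artner theorem \cite[Theorem~4.6.1]{DZ} then gives the principle for $X_n$ in the topology of pointwise convergence, with good rate function $\sup_{\mathbf t}I_{\mathbf t}$. The set $\cP$ is closed in this topology, and on it the rate function equals $S$. Paths in $\cP$ satisfy $|D_s\triangle D_t|=|s-t|$, so the pointwise and uniform topologies agree on $\cP$. \qed

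\section{The rate function}\label{sec:rate}

We prove Theorem~\ref{th:rate}. In this section $G_D$ is the continuum Green function, normalized by $-\Delta G_D(x,\cdot)=\delta_x$. The standard facts we use about superharmonic functions can be found in \cite{AGa}.

\subsection{Lipschitz domains}
Write $B=D\setminus D'$ and $m=|B|$. We may assume that $m>0$. Let $\mathcal H$ be the set of nonnegative superharmonic functions on $D$ with $h(0)\le1$.

\begin{Lemma}\label{le:max}
The supremum of $\int_B\log h$ over $\mathcal H$ is finite. It is attained by a positive function $h_*$ with $h_*(0)=1$.
\end{Lemma}

The proof is in Appendix~\ref{app:max}. Given $h\in\mathcal H$, compare $h_*$ with $(1-s)h_*+sh$ and let $s\downarrow0$. Fatou's lemma gives $\int_Bh/h_*\le m$. Put $\nu=\one_B/(mh_*)$. The choice $h=1$ shows that $\nu$ is integrable. The choice $h=G_D(x,\cdot)/G_D(x,0)$, for $x\ne0$, shows that
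\[ u:=G_D(0,\cdot)-G_D\nu\ge0\quad\text{on }D . \]
Since $u\le G_D(0,\cdot)$, it tends to zero at $\partial D$. Its extension by zero is therefore subharmonic off the origin. So $u\in\cU(D)$ and $\nu_u\ge\nu$, whence $I(D\mid D')\le\int_B\log h_*$.

Conversely, let $u\in\cU(D)$ have finite cost. It vanishes outside $\overline D$. At $x\in\partial D$, the complement of $\overline D$ has positive density. The sub-mean value inequality and upper semicontinuity then give $u(x)\le(1-c)u(x)$. Hence $u\to0$ at $\partial D$. The Riesz representation theorem now shows that
\[ G_D(\nu_u|_D)=G_D(0,\cdot)-u\le G_D(0,\cdot). \]
The function $h_*$ is the increasing limit of the Green potentials $\min\{h_*,jG_D(0,\cdot)\}$. Integrating the last inequality against their Riesz measures gives $\int_Dh_*\,d\nu_u\le h_*(0)=1$. By Jensen's inequality, $\int_B\log(m\nu_u'h_*)\le0$. Thus $I(D\mid D')\ge\int_B\log h_*$, which proves (i).

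\subsection{Smooth paths}
For $0\le s<t\le1$, the function
\[ u=\frac1{t-s}\int_s^tG_{D_\tau}(0,\cdot)\,d\tau \]
belongs to $\cU(D_t)$. The volume element is $V_\tau\,d\sigma\,d\tau$, so $\nu_u'=\omega_\tau/((t-s)V_\tau)$ on $\partial D_\tau$. Hence
\[ I(D_t\mid D_s)\le\int_s^t\int_{\partial D_\tau}V_\tau\log\frac{V_\tau}{\omega_\tau}\,d\sigma\,d\tau . \]
Summing over a partition gives ``$\le$'' in (ii).

For the converse, let $h_t$ be harmonic in $D_t$ with boundary values $V_t/\omega_t$. Then $h_t(0)=\int V_t\,d\sigma=1$, because $|D_t|=t$. By (i),
\[ I(D_t\mid D_s)\ge\int_{D_t\setminus D_s}\log h_t . \]
Fix $s_0>0$. By Schauder estimates and Hopf's lemma, the functions $\log h_t$ with $t\in[s_0,1]$ are uniformly Lipschitz. So on partitions of $[s_0,1]$ with mesh tending to zero, the sums of these lower bounds converge to the integral in (ii) taken over $[s_0,1]$. Letting $s_0\to0$ proves (ii).

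\subsection{The unique minimizer}
By Newton's theorem, $u_*=\Gamma-\Gamma*\one_{\Ball_*}$ is nonnegative and vanishes outside $\Ball_*$. Since $\nu_{u_*}=\one_{\Ball_*}$, we have $I(\Ball_*)=0$.

Now suppose that $I(D)=0$. By Pinsker's inequality, there are $u_j\in\cU(D)$ with $\nu_{u_j}\to\one_D$ in total variation. Let $\|\cdot\|$ denote the total mass of a signed measure. For $v\in L^1$ vanishing outside $D$, we have
\[ \|v\|_1\le\|v-e^\Delta v\|_1+\int_D|e^\Delta v|\le\|\Delta v\|+(4\pi)^{-d/2}\|v\|_1 . \]
Applying this to $u_j-u_l$ shows that $u_j$ converges in $L^1$ to some $u\in\cU(D)$, with $\nu_u=\one_D$.

The function $w=u-u_*$ is integrable and satisfies $\Delta w=\one_D-\one_{\Ball_*}$. It is therefore continuous and tends to zero at infinity. The open set $\{w>0\}$ is contained in $D$ up to a null set, so $w$ is subharmonic on it. By the maximum principle this set is empty. Hence $u=0$ outside $\Ball_*$, and so $\one_D=\Delta u=0$ a.e.\ there. Since $|D|=1$, we conclude that $D=\Ball_*$. \qed

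\appendix

\section{Proof of Lemma \ref{le:deep}}\label{app:deep}

In this appendix, constants may depend on $N$ and $A$. For $y\in R_0$, let $\ell(y)\ge1$ be the distance from $y$ to level $1$. Fourier decomposition in the horizontal coordinate gives, for $x,y\in R_0$,
\[ G_{R_0}(y,x)=\frac4N\min\{\ell(x),\ell(y)\}+O\big(e^{-c|\ell(x)-\ell(y)|}\big). \]
The difference $G_A(y,x)-G_{R_0}(y,x)$ is the mean of $G_A(z,x)$, where $z$ is the point at which the walk from $y$ hits level $1$. We have $G_A(z,x)\le G_A(z,z)\le C$. By \eqref{eq:doeblin}, the law of $z$ is within $O(e^{-c\ell(y)})$ of uniform. Therefore
\[ \gamma(x)-G_A(y,x)=\frac4N\big(\ell(x)-\ell(y)\big)_++O\big(e^{-c|\ell(x)-\ell(y)|}+e^{-c\ell(y)}\big). \]
For the finitely many $y\in A\setminus R_0$, we simply use $\gamma(x)-G_A(y,x)\ge-G_A(y,y)$.

Almost surely there is a finite random $\Xi$ such that $E_y\le\Xi\,\ell(y)$ on $R_0$ and $E_y\le\Xi$ on $A\setminus R_0$. Also, almost surely, $\sum_{\ell(y)\le\ell/2}E_y\ge c\ell$ for all large $\ell$. If $x\in B_M$, then $B_M$ contains every $y\in R_0$ with $\ell(y)\le\ell(x)$. So for $\ell(x)$ large, uniformly in $M$,
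\[ F_M(x)\ge c\,\ell(x)^2-C\,\Xi\,\ell(x)>0 . \]
\qed

\section{Proof of Lemma \ref{le:max}}\label{app:max}

We first recall why a small power of a superharmonic function is integrable on a Lipschitz domain (cf.\ \cite{MS}). Put $\delta(x)=\dist(x,\partial D)$, and let $\bar h(x)$ be the mean of $h$ over $\Ball(x,\delta(x)/10)$. If $|x-x'|\le\delta(x)/10$ and $z\in\Ball(x,\delta(x)/10)$, then
\[ \Ball(x',\delta(x')/10)\subseteq\Ball(z,\delta(x)/2)\subseteq D . \]
The super-mean value inequality at $z$ therefore gives $\bar h(x')\le C\bar h(x)$.

In a Lipschitz domain, $x$ is joined to $0$ by a chain of at most $C\log(C/\delta(x))$ such steps. Hence $\bar h(x)\le C\delta(x)^{-K}$ for some $K\ge1$, uniformly over $h\in\mathcal H$. With $p=1/(2K)$, Jensen's inequality on a Whitney covering gives
\[ \sup_{h\in\mathcal H}\int_Dh^p\le C\int_D\delta(x)^{-1/2}\,dx<\infty . \]
So the functions $(\log h)_+$, for $h\in\mathcal H$, are uniformly integrable, and the supremum in the lemma is finite. It is nonnegative because $1\in\mathcal H$.

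A maximizing sequence is bounded in $L^1_{\rm loc}(D)$. A subsequence therefore converges in $L^1_{\rm loc}$ and a.e.\ to a nonnegative superharmonic function $h_*$. The means of $h_*$ over small balls around $0$ are at most $1$, so $h_*\in\mathcal H$. By uniform integrability and Fatou's lemma, $h_*$ attains the supremum. In particular it is not identically zero, and so it is positive. Finally $h_*(0)=1$, since otherwise a multiple of $h_*$ would do better. \qed

\end{document}
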